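# Learning Sparse Quantum Hamiltonians in Polynomial Time down to Temperature $1/\log n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how to learn an $n$-qubit Hamiltonian of bounded locality and degree from copies of its Gibbs state at inverse temperature $\beta$. It is known that $e^{\Omega(\beta)}$ copies are necessary. Efficient algorithms with an exponent linear in $\beta$ have been available only on lattices. On general graphs the best running time has been $\mathrm{poly}(n)\,\varepsilon^{-O(\beta^2)}$ for accuracy $\varepsilon$, with the graph given in advance. We give an algorithm for arbitrary, unknown graphs which uses $\mathrm{poly}(n)\,e^{O(\beta)}/(\beta\varepsilon)^2$ copies and runs in time polynomial in this number. Hence learning takes polynomial time for all $1\le\beta=O(\log n)$, which is the entire low-temperature range in which polynomially many copies can suffice. We also show that, without a restriction on time, recovering the graph takes $e^{\Theta(\beta)}\log n$ copies.

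**Keywords:** Hamiltonian learning; quantum Gibbs states; structure learning; detailed balance; sample complexity.

## 1. Introduction

Gibbs states of local Hamiltonians are the quantum counterpart of graphical models. A basic inferential task is to recover the interactions from independent copies of the state. For classical models of bounded degree, the cost of this task is exponential in the inverse temperature $\beta$, with an exponent linear in $\beta$ on every graph. For quantum models, efficient algorithms with a linear exponent have required lattice geometry.

This paper removes the geometric assumption. Fix $k\ge2$, and let $\mathcal P$ be the set of non-identity Pauli strings on $n\ge2$ qubits that act on at most $k$ qubits. For $x\in\mathbb R^{\mathcal P}$ define the Hamiltonian and its *width* by
$$H(x)=\sum_{P\in\mathcal P}x_PP,\qquad w(x)=\max_{j\in[n]}\ \sum_{P\text{ acts on }j}|x_P|.$$
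The *terms* of $x$ are the strings with $x_P\neq0$. Its interaction graph joins two qubits when a term acts on both. For $d\ge2$, our parameter space is
$$\mathcal H(d)=\{h\in\mathbb R^{\mathcal P}\mid w(h)\le1,\ \text{at most $d$ terms act on each qubit}\}.$$
We are given $k,d,\beta$ and copies of
$$\rho=\rho_h=e^{-\beta H(h)}/\operatorname{tr}e^{-\beta H(h)},\qquad h\in\mathcal H(d).$$
The terms of $h$ are unknown. The other common normalization, $|h_P|\le1$, reduces to ours on replacing $(\beta,\varepsilon)$ by $(d\beta,\varepsilon/d)$. We consider two goals.

**Parameter learning.** Estimate every $h_P$ within $\varepsilon$.

**Structure learning.** Identify the terms of $h$, given that $h$ lies in the subclass $\mathcal H(d,\alpha)$ where all nonzero coefficients have magnitude at least $\alpha$.

The obstacle on general graphs is the following. To test a candidate Hamiltonian at cost $e^{O(\beta)}$, one cuts off the large energy transfers of a local operator by averaging its time evolution. A sharp cutoff in energy leaves slowly decaying tails in time. On a lattice the evolved operator reaches polynomially many qubits, so these tails are harmless. On an expander it reaches exponentially many, and the resulting error bounds exceed the signal.

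### 1.1. Contributions

The paper makes three contributions.

First, we construct a measurable vector field that points toward the true parameter, with a strength of $e^{-O(\beta)}/\mathrm{poly}(n)$ on every graph (Theorem 2.1). The main new idea is to replace the commutator with the estimation error by a finite rotation generated by that error. A rotation does not amplify the time tails, however many qubits they reach. An additional component of the field guarantees that the rotation nearly preserves the state.

Second, we turn this field into an algorithm that learns both structure and parameters from
$$n^{C}d^{C\beta}\,\frac{\log(1/\delta)}{\beta^2\varepsilon^2}$$
copies, with failure probability $\delta$, in time polynomial in the same parameters (Theorem 3.1). Here $C$ depends only on $k$. For bounded degree, the computational and statistical thresholds therefore both lie at $\beta\asymp\log n$.

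Third, for fixed $k,d,\alpha$ we show that the sample complexity of structure learning is $e^{\Theta(\beta)}\log(n/\delta)$ (Theorem 4.1). The measurement attaining this bound is not computationally efficient.

### 1.2. Related Work

For Ising models, Santhanam and Wainwright (2012) established the exponential dependence on $\beta$. Vuffray et al. (2016) and Klivans and Meka (2017) attained a linear exponent efficiently.

In the quantum case, Anshu et al. (2021) proved a polynomial sample bound on lattices. Haah, Kothari and Tang (2022) gave an optimal algorithm at high temperature, together with a lower bound at all temperatures. Lewis, Tang and Wright (2026) treated unknown structure at high temperature.

At low temperature and with a known bounded-degree graph, Bakshi et al. (2024) obtained time $\mathrm{poly}(n,\varepsilon^{-e^{O(\beta)}})$. Narayanan (2024) improved this to $\mathrm{poly}(n)\,\varepsilon^{-O(\beta^2)}$. The latter bound is polynomial for $\beta=O(\sqrt{\log n})$ at constant accuracy, and only for $\beta=O(1)$ at inverse polynomial accuracy. Chen, Anshu and Nguyen (2025) achieved logarithmic dependence on $n$. Their prefactor is $e^{\mathrm{poly}(\beta)}$ on lattices and doubly exponential in $\beta^4$ on general graphs. They list general graphs and structure learning as open problems.

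The closest works are those of Bergamaschi (2026) and Yang (2026). Bergamaschi introduced the stationarity test, which measures how local observables change under a detailed-balance dynamics built from a candidate Hamiltonian. Yang proved a coercivity bound for this test with loss $e^{-O(\beta)}$. This gives an efficient algorithm on lattices with $\widetilde O(e^{O(\beta)}\varepsilon^{-2}\log(n/\delta))$ copies. On a known lattice, Yang's dependence on $n$ is better than that of Theorem 3.1. Wang, Ye and Chen (2026) study learning from metastable states. The preprint arXiv:2612.44463 obtains a linear exponent for the maximum-entropy estimator with known terms, an estimator that involves the partition function. To our knowledge, no earlier algorithm runs in time $\mathrm{poly}(n,e^\beta)$ on all bounded-degree graphs, even if the graph is given and $\varepsilon$ is constant.

Several of our ingredients come from earlier work. One component of our field is a stationarity test, for a generator of the kind constructed by Park (2000) and Chen, Kastoryano and Gilyén (2023). Identity (6.6) is a version of the Fisher information formula of Bergamaschi, Chen and Vazirani (2025). The other component uses the commutation of a state with its Hamiltonian, as do Bairey, Arad and Lindner (2019) and Bakshi et al. (2024). Random local unitaries were used to extract coefficients by Anshu et al. (2021), and repeated halving of the error by Chen, Anshu and Nguyen (2025).

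### 1.3. Notation

Let $M=|\mathcal P|\le(4n)^k$. We may assume $d\le M$. The number of qubits on which $P$ acts is $|P|$. The vector $x_{>\ell}$ keeps the coordinates of $x$ with $|P|>\ell$ and sets the others to zero.

For operators, $\|\cdot\|$ is the operator norm and $\|\cdot\|_p$ is the Schatten norm. For Hermitian $G$ and $z\in\mathbb C$, write $\operatorname{ad}_GX=[G,X]$ and $X_G(z)=e^{izG}Xe^{-izG}$. For a state $\omega$, write $\omega(X)=\operatorname{tr}(\omega X)$.

The constant $C$ may change from line to line. It depends only on $k$, except in Section 4 and Appendix B.

### 1.4. Organization of the Paper

Section 2 defines the vector field and states its coercivity. Section 3 gives the algorithm and the temperature threshold. Section 4 treats structure learning from logarithmically many copies, and Section 5 lists the remaining questions. Theorem 2.1 is proved in Section 6. The other proofs are in the appendices.

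## 2. A Coercive Score on Arbitrary Graphs

Throughout, $x$ is a candidate parameter, and we abbreviate
$$H=H(h),\qquad K=H(x),\qquad v=h-x,\qquad V=H(v).$$

Let $\varphi$ be the probability density proportional to $(\sin(u/4)/(u/4))^4$. Its Fourier transform $\hat\varphi$ takes values in $[0,1]$ and vanishes outside $[-1,1]$. Its first absolute moment $\mu_1$ is finite and exceeds $1$.

**Definition 2.1 (Energy Filter).** For an integer $m\ge1$ put $\Omega=48k\mu_1m$. For Hermitian $G$ define
$$J_GX=\int\varphi(u)\,X_G(u/\Omega)\,du,\qquad \Phi_G=1-(1-J_G)^m .$$

**Definition 2.2 (Score).** Let $f(t)=2/\cosh(2\pi t)$, which is a probability density. For each of the $3n$ single-qubit Pauli operators $A$, put $b_A(z)=(\Phi_KA)_K(\beta z)$. Define
$$O_{A,P}=\frac1\beta\int f(t)\Big([b_A(t),P]\,b_A(t+\tfrac i2)-b_A(t-\tfrac i2)\,[b_A(t),P]\Big)dt,\qquad O_{0,P}=\frac1\beta[K,[P,K]].$$
The score $F(x)\in\mathbb R^{\mathcal P}$ has coordinates
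$$F_P(x)=\rho(O_{0,P})+\sum_A\rho(O_{A,P}).$$

These observables are Hermitian because $b_A(z)^\dagger=b_A(\bar z)$. They are built from the candidate alone, so $F(x)$ can be estimated from copies of $\rho$.

**Theorem 2.1 (Coercivity).** *There is a constant $C_0$, depending only on $k$, with the following property. Let $\Lambda=e^{C_0m(1+\beta)}$ and $\psi(t)=t^{1/2}+t^{1/16}$. Suppose that $w(h)\le1$ and $w(v)\le2r$, where $0<r\le1$. Then*
$$\mathcal E(x):=\langle h-x,F(x)\rangle\ge0,\qquad \max_P|F_P(x)|\le n^2\Lambda r,$$
*and every $P\in\mathcal P$ satisfies*
$$|v_P|\le w(v_{>|P|})+C_02^{-m}r+n\Lambda r\,\psi\big(\mathcal E(x)/r^2\big).\tag{2.1}$$

The theorem makes no assumption on the degree or the geometry. The filter error in (2.1) is proportional to the current error scale $r$. One filter therefore serves at all accuracies, which is why $\beta$ will not appear in the exponent of $1/\varepsilon$.

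*Proof Sketch.* The argument has four steps, carried out in Section 6.

**Step 1** (*Filter bounds*). The filter changes local operators by $O(8^{-m})$ in norm. It limits their growth in imaginary time to $e^{O(m(1+\beta))}$.

**Step 2** (*Positivity*). The quantity $\mathcal E$ is a sum of squares. It controls both $[V,\rho]$ and a $\rho$-weighted norm of $[V,b_A(z)]$.

**Step 3** (*Finite rotation*). Together, these two bounds show that conjugation by $e^{iuV}$ nearly fixes $b_A(z)$ in the weighted norm, for $u$ of order $2^{-m}/r$.

**Step 4** (*Extracting a coefficient*). Conjugation is an isometry, so we can replace $b_A(z)$ by $A$ without any volume factor. Expanding in $u$ only after this replacement yields $v_P$. ∎

## 3. Score Ascent

The algorithm repeatedly moves the candidate in the direction of its score. We first record the cost of estimating that direction.

**Lemma 3.1.** *Let $w(x)\le3$, $0<\xi\le1$ and $0<\delta'<1$, and put $Q=ne^{m(1+\beta)}$. The value $F_P(x)$ can be estimated within $\xi$, with failure probability at most $\delta'$, from $Q^C(\beta\xi)^{-2}\log(2/\delta')$ copies. Each copy is measured separately, in time $\mathrm{poly}(Q,1/\beta,1/\xi)$.*

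### 3.1. Ascent on a Convex Set

Let $\theta\in(0,1/2]$. Take the smallest $m\ge1$ with $C_02^{-m}\le\theta/2$, so that $\Lambda\le\theta^{-C(1+\beta)}$. Set
$$e_*=\Big(\frac{\theta}{4n\Lambda}\Big)^{16},\qquad T=\Big\lceil\Big(\frac{8Mn^2\Lambda}{e_*}\Big)^2\Big\rceil,\qquad \eta=\frac1{n^2\Lambda\sqrt T}.$$

**Algorithm 1** ($\mathrm{Ascent}(\mathcal X,r,\theta)$).

1. Choose any $x^1\in\mathcal X$.
2. For $t=1,\dots,T$, use fresh copies to obtain a vector $g^t$ within $\xi=e_*r/(4M)$ of $F(x^t)$ in each coordinate. Let $x^{t+1}$ be the Euclidean projection of $x^t+\eta g^t$ onto $\mathcal X$.
3. Return $\bar x=T^{-1}\sum_{t\le T}x^t$.

**Proposition 3.1.** *Let $w(h)\le1$ and $0<r\le1$. Let $\mathcal X$ be a closed convex set containing $h$, on which $w(h-x)\le2r$. If all estimates have the stated accuracy, then every $P$ satisfies*
$$|h_P-\bar x_P|\le\max_{x\in\mathcal X}w\big((h-x)_{>|P|}\big)+\theta r .$$

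### 3.2. Learning the Hamiltonian

The iterates need not be sparse, and many small terms of high weight can imitate one term of lower weight. We therefore estimate and threshold the coefficients in decreasing order of weight.

**Algorithm 2** (Hamiltonian Learning). Set $\theta=(4d+1)^{-k}$, $y=0$ and $r=1$. While $r>\varepsilon$, do the following.

1. Set $z=0$ and $\gamma=0$.
2. For $\ell=k,\dots,1$:
   - Let $\mathcal X=\{x\mid w(x-y)\le r,\ w((x-z)_{>\ell})\le\gamma r\}$, and abort if it is empty.
   - Compute $\bar x=\mathrm{Ascent}(\mathcal X,r,\theta)$.
   - For each $P$ with $|P|=\ell$ and $|\bar x_P|>(2\gamma+\theta)r$, set $z_P=\bar x_P$.
   - Replace $\gamma$ by $\gamma+2d(2\gamma+\theta)$.
3. Replace $y$ by $z$ and $r$ by $r/2$.

Return $\hat h=y$.

**Theorem 3.1 (Efficient Learning).** *Let $\beta>0$, $\varepsilon,\delta\in(0,1/2)$ and $h\in\mathcal H(d)$. With probability at least $1-\delta$, the output of Algorithm 2 satisfies $w(\hat h-h)\le\varepsilon$, and every term of $\hat h$ is a term of $h$. The algorithm uses at most*
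$$n^Cd^{C\beta}\,\frac{\log(1/\delta)}{\beta^2\varepsilon^2}$$
*copies, measured one at a time, where $C$ depends only on $k$. Its total quantum and classical running time is $\mathrm{poly}(n,d^\beta,1/\beta,1/\varepsilon)\log(1/\delta)$.*

In particular, any $\varepsilon<\alpha$ gives exact structure recovery on $\mathcal H(d,\alpha)$.

### 3.3. The Temperature Threshold

The following lower bound is due to Haah, Kothari and Tang (2022). Appendix A includes a short proof in our normalization.

**Proposition 3.2.** *Let $\alpha,\delta\le1/4$. Structure learning on $\mathcal H(2,\alpha)$ with failure probability $\delta$ requires at least*
$$c\,e^{2\beta}(\beta\alpha)^{-2}\log(n/\delta)$$
*copies, where $c>0$ is an absolute constant. So does parameter learning with $\varepsilon=\alpha/3$.*

Combining it with Theorem 3.1 locates the threshold.

**Corollary 3.1.** *Fix $k,d\ge2$ and $\delta=1/4$. Let $\beta\ge1$ and $n^{-O(1)}\le\varepsilon\le1/12$. If $\beta=O(\log n)$, then $\mathcal H(d)$ can be learned to accuracy $\varepsilon$ in time $\mathrm{poly}(n)$. If $\beta/\log n\to\infty$, no procedure can do so from $\mathrm{poly}(n)$ copies.*

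## 4. Structure Learning from Logarithmically Many Copies

Theorem 3.1 uses polynomially many copies in $n$, whereas the lower bound is logarithmic. We now show that the linear exponent and the logarithm can be attained together if running time is unrestricted. In this section, constants may depend on $k$, $d$ and $\alpha$.

**Theorem 4.1.** *For $\beta\ge1$ and $\delta\in(0,1/2)$, there is a joint measurement on $e^{C\beta}\log(n/\delta)$ copies which, for every $h\in\mathcal H(d,\alpha)$, returns the terms of $h$ with probability at least $1-\delta$.*

The proof groups together Hamiltonians that nearly agree around a small set of qubits.

**Definition 4.1 (Cell).** Let $S\subseteq[n]$ and $R\in\mathbb N$. Call a term of $h$ *nearby* if it acts on a qubit within distance $R$ of $S$ in the interaction graph of $h$. Two elements of $\mathcal H(d,\alpha)$ lie in the same $(S,R)$-cell if they have the same nearby terms, and the corresponding coefficients lie in the same intervals of a fixed grid of mesh $(ekd)^{-R}$.

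At low temperature, Gibbs states from one cell can have very different marginals on $S$. Nevertheless, cells with different structure have well separated convex hulls.

**Lemma 4.1 (Separation).** *For $\beta\ge1$ there is an integer $R\le C\beta$ with the following property. Let $j\in S$ and $|S|\le2kd$. Take two $(S,R)$-cells in which every term acting on $j$ is supported in $S$. Suppose that some string $P$ acting on $j$ is a term in one cell but not in the other. If $\omega$ and $\omega'$ are mixtures of Gibbs states from the respective cells, then*
$$\|\omega-\omega'\|_1>e^{-R}.$$

The lemma is a quantitative form of the uniqueness of the modular group of a state. Its proof applies the equilibrium identities of the two Hamiltonians alternately. This shows that an excitation cannot have high energy for one Hamiltonian and low energy for the other.

## 5. Discussion

We have shown that the cost of learning a bounded-degree quantum Hamiltonian has an exponent linear in $\beta$, without geometric assumptions or knowledge of the graph. Three questions remain. We do not know whether a single procedure can combine the running time of Theorem 3.1 with the sample size of Theorem 4.1. The exponent in Theorem 4.1 depends on $\alpha$, whereas the lower bound suggests only a prefactor $\alpha^{-2}$. Finally, the exponent in Theorem 3.1 is $O(\beta\log d)$, and we do not know whether the factor $\log d$ is necessary.

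## 6. Proof of Theorem 2.1

In this section $\Lambda$ stands for $e^{Cm(1+\beta)}$, with a constant that may increase from line to line. Note that $w(x)\le3$, $\|H\|\le n$ and $\|V\|\le2nr$.

Let $E_a$ be the eigenvalues of $H$, and let $p_a$ be the corresponding eigenvalues of $\rho$. For $|s|\le1/2$ define a norm by
$$\|X\|_{(s)}^2=\operatorname{tr}\big(X^\dagger\rho^{1/2-s}X\rho^{1/2+s}\big)=\sum_{a,b}|X_{ab}|^2p_a^{1/2-s}p_b^{1/2+s}.$$

**Step 1** (*Filter Bounds*).

Let $U$ be a Pauli string of weight at most $k$. Then
$$\big\|[H(x_l),\dots,[H(x_1),U]\dots]\big\|\le l!\prod_{j=1}^l2k\,w(x_j).\tag{6.1}$$
Indeed, before the $j$th commutator all strings in the expansion have weight at most $jk$. That commutator therefore multiplies the sum of the absolute coefficients by at most $2jk\,w(x_j)$.

Call $X$ *regular* for $G$ if $\|\operatorname{ad}_G^lX\|\le2(6k)^ll!$ for all $l\ge0$. By (6.1), Pauli strings of weight at most $k$ are regular for both $H$ and $K$.

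The map $J_G$ is a contraction, commutes with $\operatorname{ad}_G$, and satisfies $\|(1-J_G)X\|\le(\mu_1/\Omega)\|\operatorname{ad}_GX\|$. Iterating this bound $m$ times gives
$$\|X-\Phi_GX\|\le2\cdot8^{-m}\quad\text{for regular }X.\tag{6.2}$$

Next, $\Phi_G=J_G\sum_{l<m}(1-J_G)^l$. By analytic continuation,
$$(J_GX)_G(z)=\int\varphi(u-\Omega z)X_G(u/\Omega)\,du,\qquad\text{where}\quad|\varphi(u+iy)|\le\frac{Ce^{|y|}}{(1+|u|)^4}.$$
Consequently every $X$ satisfies
$$\|\Phi_GX\|\le2^m\|X\|,\qquad\|(\Phi_GX)_G(z)\|\le C2^me^{\Omega|\operatorname{Im}z|}\|X\|.\tag{6.3}$$

In particular, $\|b_A(z)\|\le C2^m$ on the disc $\beta\Omega|z|\le1$. The Schwarz lemma and (6.2) now give
$$\|b_A(z)-A\|\le C8^{-m}\qquad\text{whenever }\beta\Omega|z|\le16^{-m}.\tag{6.4}$$

**Step 2** (*Positivity*).

Write $\mathcal E=\mathcal E_0+\sum_A\mathcal E_A$, following the decomposition of the score. Fix $A$ and put $b=b_A$. Direct differentiation shows that
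$$\frac d{ds}\,\rho^{1/2-s}b(t+is)\rho^{1/2+s}=\beta\,\rho^{1/2-s}[V,b(t+is)]\rho^{1/2+s}.$$
The integral of the left side over $|s|\le1/2$ is $b(t+\frac i2)\rho-\rho\,b(t-\frac i2)$. By cyclicity of the trace,
$$\rho(O_{A,P})=\int_{-1/2}^{1/2}\!\int f(t)\operatorname{tr}\Big([b(t),P]\,\rho^{1/2-s}[V,b(t+is)]\rho^{1/2+s}\Big)dt\,ds.\tag{6.5}$$
Hölder's inequality and (6.3) give $|\rho(O_{A,P})|\le\Lambda nr$.

Multiply (6.5) by $v_P$ and sum over $P$. The function $f$ is analytic for $|\operatorname{Im}t|<1/4$ and decays exponentially in $|\operatorname{Re}t|$. So for each $|s|<1/2$ we may shift $t$ to $t-is/2$. Since $[b(\bar z),V]=[V,b(z)]^\dagger$, taking real parts yields
$$\mathcal E_A=\int_{-1/2}^{1/2}\!\int\operatorname{Re}f(t-\tfrac{is}2)\,\big\|[V,b(t+\tfrac{is}2)]\big\|_{(s)}^2\,dt\,ds.\tag{6.6}$$
The weight in this integral is
$$\operatorname{Re}f(t-\tfrac{is}2)=\frac{2\cosh(2\pi t)\cos(\pi s)}{\cosh^2(2\pi t)-\sin^2(\pi s)}\ge\frac{2\cos(\pi s)}{\cosh(2\pi t)}.$$
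It is positive, and it is at least $1$ when $|t|,|s|\le1/8$. In particular $\mathcal E_A\ge0$.

For the remaining component, $[V,K]=[H,K]$. Moreover $|K_{ab}|=|V_{ab}|$ whenever $E_a\ne E_b$. Hence
$$\mathcal E_0=\beta^{-1}\rho([K,[H,K]])=\beta^{-2}\sum_{a,b}(p_a-p_b)(\log p_a-\log p_b)|V_{ab}|^2.$$
We have $(p-q)(\log p-\log q)\ge4(\sqrt p-\sqrt q)^2$ and $\|[V,\rho]\|_1\le2\|[V,\rho^{1/2}]\|_2$. It follows that $\mathcal E\ge\mathcal E_0\ge0$ and
$$\|[V,\rho]\|_1\le\beta\sqrt{\mathcal E}.\tag{6.7}$$

Finally, $\rho(O_{0,P})=\beta^{-1}\operatorname{tr}([V,\rho][P,K])$. Duhamel's formula gives $\|[V,\rho]\|_1\le\beta\|[V,H]\|\le4\beta n^2r$, while $\|[P,K]\|\le6k$. Together with the bound after (6.5), this proves $|F_P(x)|\le n^2\Lambda r$.

**Step 3** (*Finite Rotation*).

Fix $P$, and choose a single-qubit Pauli operator $A$ that anticommutes with it. Put $\tau=16^{-m}/(2\Omega(1+\beta))$. By (6.6), there are $t,s\in[-\tau,\tau]$ such that
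$$B=b_A(t+is/2)\quad\text{and}\quad Y=[V,B]\qquad\text{satisfy}\qquad\|Y\|_{(s)}\le\frac{\sqrt{\mathcal E}}{2\tau}.$$
By (6.4), we have $\|B-A\|\le C8^{-m}$. It follows that $\|Y\|\le Cnr$.

Set $u_0=2^{-m}/(8kr)$, and define
$$Z=A_V(u_0)-A,\qquad Z'=B_V(u_0)-B=i\int_0^{u_0}Y_V(u)\,du .$$
Conjugation by a unitary preserves the operator norm, so
$$\|Z-Z'\|\le2\|A-B\|\le C8^{-m}.\tag{6.8}$$
This estimate takes the place of any assumption on the growth of the graph.

We next bound $\|Z'\|_{(s)}$. For $0\le u\le u_0$ let $\rho_u=e^{-iuV}\rho e^{iuV}$ and $\Delta=\|\rho_u-\rho\|_1$. Then $\Delta\le2$, and (6.7) gives $\Delta\le\beta\sqrt{\mathcal E}/r$. Also,
$$\|Y_V(u)\|_{(s)}^2=\operatorname{tr}\big(Y^\dagger\rho_u^{1/2-s}Y\rho_u^{1/2+s}\big).$$
Ando (1988) proved that, for positive matrices $\sigma,\sigma'$ and $0<p\le1$,
$$\|\sigma^p-\sigma'^p\|_{1/p}\le\|\sigma-\sigma'\|_1^p .$$
Replace the two powers of $\rho_u$ by powers of $\rho$, one at a time. Ando's and Hölder's inequalities give
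$$\|Y_V(u)\|_{(s)}^2\le\|Y\|_{(s)}^2+\|Y\|^2\big(\Delta^{1/2-s}+\Delta^{1/2+s}\big)\le\|Y\|_{(s)}^2+4\|Y\|^2\Delta^{1/4}.$$
Since $u_0\le1/r$, we conclude that
$$\|Z'\|_{(s)}\le\frac{\sqrt{\mathcal E}}{2\tau r}+Cn\Big(\frac{\beta\sqrt{\mathcal E}}r\Big)^{1/8}\le n\Lambda\,\psi(\mathcal E/r^2).\tag{6.9}$$

We need two properties of $Z$. First, Taylor's formula and (6.1) give
$$\|Z-iu_0[V,A]\|\le16k^2r^2u_0^2\le4^{-m}.\tag{6.10}$$
Second, $Z$ is regular for $H$. To see this, expand $A_V(u_0)$ as a power series and apply (6.1). With $q=4kru_0\le1/2$,
$$\|\operatorname{ad}_H^lZ\|\le(2k)^l\,l!\sum_{j\ge0}\binom{l+j}jq^j=\frac{(2k)^l\,l!}{(1-q)^{l+1}}\le2(4k)^l\,l!.$$

**Step 4** (*Extracting a Coefficient*).

Let $S$ be the support of $P$. Write $V=\sum_QQ\otimes W_Q$, where $Q$ runs over the Pauli strings on $S$ and $W_Q$ acts on $S^c$. Then
$$[V,A]=2\sum_{Q:\,QA=-AQ}QA\otimes W_Q,\qquad\|W_P-v_PI\|\le w(v_{>|P|}).$$
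Let $U$ be a uniformly random Pauli string on $S$, with the identity allowed. The mean of $U\rho U^\dagger$ is $2^{-|S|}I\otimes\rho_{S^c}$. Orthogonality of the strings $QA$ therefore gives
$$\mathbb E\,\|[V,A]U\rho^{1/2}\|_2^2=4\sum_{Q:\,QA=-AQ}\|W_Q\rho_{S^c}^{1/2}\|_2^2 .$$
Keeping only the summand $Q=P$, we find a string $U$ for which
$$\|[V,A]U\rho^{1/2}\|_2\ge2\big(|v_P|-w(v_{>|P|})\big).\tag{6.11}$$

We now filter with the true Hamiltonian, which is needed only for the analysis. Put $\tilde U=\Phi_HU$ and $\tilde Z=\Phi_HZ'$. Both $U$ and $Z$ are regular for $H$. By (6.2), (6.3) and (6.8),
$$\|U-\tilde U\|\le2\cdot8^{-m},\qquad\|Z-\tilde Z\|\le2\cdot8^{-m}+2^m\|Z-Z'\|\le C4^{-m}.$$
Hence $\|ZU-\tilde Z\tilde U\|\le C4^{-m}$.

In the eigenbasis of $H$, the map $\Phi_H$ multiplies entry $(a,b)$ by
$$1-\big(1-\hat\varphi((E_a-E_b)/\Omega)\big)^m .$$
This factor lies in $[0,1]$, and it vanishes unless $p_b/p_a\le e^{\beta\Omega}$. Therefore
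$$\|\tilde Z\rho^{1/2}\|_2^2=\sum_{a,b}|\tilde Z_{ab}|^2p_b\le e^{\beta\Omega}\|Z'\|_{(s)}^2 .$$
Moreover, (6.3) gives $\|\rho^{-1/2}\tilde U\rho^{1/2}\|\le C2^me^{\beta\Omega/2}$. It follows that
$$\|ZU\rho^{1/2}\|_2\le C4^{-m}+\|\tilde Z\rho^{1/2}\|_2\,\|\rho^{-1/2}\tilde U\rho^{1/2}\|\le C4^{-m}+\Lambda\|Z'\|_{(s)}.$$
Combining this with (6.9), (6.10) and (6.11), we obtain
$$2u_0\big(|v_P|-w(v_{>|P|})\big)\le C4^{-m}+n\Lambda\,\psi(\mathcal E/r^2).$$
Division by $2u_0=2^{-m}/(4kr)$ proves (2.1). ∎

## Appendix A. Proofs for Section 3

**Proof of Lemma 3.1.** Let $|y|\le1/2$. The representation preceding (6.3) expresses $b_A(t+iy)$ as an integral of the unitaries $A_K(u)$ against an explicit smooth kernel. This kernel has $L^1$ norm at most $Q^C$ and first absolute moment at most $Q^C(1+|t|)$. By the proof of (6.1), $O_{0,P}$ is a combination of Pauli strings with total absolute coefficient at most $C/\beta$.

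Thus $O_{0,P}+\sum_AO_{A,P}$ is an integral of unitaries against a complex measure of total variation at most $Q^C/\beta$. Each unitary is a product of a bounded number of Pauli strings and evolutions $e^{iuK}$.

By Markov's inequality, restricting all times to size $\mathrm{poly}(Q,1/\beta,1/\xi)$ changes the observable by at most $\xi/8$. A Riemann sum with polynomially many nodes adds error at most $\xi/8$. So does a polynomial-size product formula for the controlled evolutions (Lloyd, 1996).

Sample a unitary with probability proportional to the modulus of its coefficient. Apply the Hadamard test, including the phase of the coefficient, to one copy of $\rho$. After rescaling, the outcome has magnitude at most $Q^C/\beta$ and mean within $\xi/2$ of $F_P(x)$. Hoeffding's inequality completes the proof. ∎

**Proof of Proposition 3.1.** We use the argument of Zinkevich (2003). Projection does not increase the distance to $h$, so
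$$2\eta\langle h-x^t,g^t\rangle\le\|h-x^t\|_2^2-\|h-x^{t+1}\|_2^2+\eta^2\|g^t\|_2^2 .$$
Here $\|h-x^1\|_2\le2r\sqrt M$, and Theorem 2.1 gives $\|g^t\|_2\le2n^2\Lambda r\sqrt M$. Summing over $t$ and accounting for the estimation error yields
$$\frac1T\sum_{t\le T}\mathcal E(x^t)\le\frac{4Mn^2\Lambda r^2}{\sqrt T}+2rM\xi\le e_*r^2 .$$
Now average (2.1) over $t$. The function $\psi$ is increasing and concave, and $n\Lambda\psi(e_*)\le2n\Lambda e_*^{1/16}=\theta/2$. The claim follows from Jensen's inequality and the choice of $m$. ∎

**Proof of Theorem 3.1.** Suppose first that all estimates are accurate. We show by induction that, whenever level $\ell$ begins,
$$w(h-y)\le r,\qquad w\big((h-z)_{>\ell}\big)\le\gamma r .$$
Both inequalities hold initially.

They imply that $h\in\mathcal X$. They also imply $w(h-x)\le2r$ and $w((h-x)_{>\ell})\le2\gamma r$ on $\mathcal X$. Proposition 3.1 then gives
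$$|h_P-\bar x_P|\le(2\gamma+\theta)r\qquad\text{for }|P|=\ell .$$
Thresholding therefore leaves $z_P=0$ whenever $h_P=0$. For the other strings of weight $\ell$, the error is at most $2(2\gamma+\theta)r$. At most $d$ of these act on any qubit, so the update of $\gamma$ preserves the second inequality.

Each update multiplies $\gamma+\theta/2$ by $4d+1$. After $k$ levels,
$$\gamma=\tfrac\theta2\big((4d+1)^k-1\big)\le\tfrac12 .$$
Thus $w(h-z)\le r/2$. This completes the induction and proves both assertions about $\hat h$.

Assign total failure probability $\delta\varepsilon/(2r)$ to the stage with scale $r$, divided equally among its $kMT$ estimates. These probabilities sum to at most $\delta$. Since $m\le C\log d$ and $d\le M$, the quantities $Q,\Lambda,M,T$ and $1/e_*$ are all at most $n^Cd^{C\beta}$. By Lemma 3.1, the number of copies is at most
$$n^Cd^{C\beta}\sum_{j\ge0:\ r=2^{-j}>\varepsilon}\frac1{\beta^2r^2}\log\frac{2r}{\delta\varepsilon}\le n^Cd^{C\beta}\,\frac{\log(1/\delta)}{\beta^2\varepsilon^2}.$$

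After introducing variables for absolute values, each projection is a convex quadratic program of polynomial size. Its input can be rounded to inverse polynomial precision, with the rounding absorbed into the permitted error of $g^t$. The running time bound follows. ∎

**Proof of Proposition 3.2.** In this proof $Z_j$ is the Pauli $Z$ operator on qubit $j$. Let $H_0=\frac12\sum_jZ_j$. For $1\le l\le n'=\lfloor n/2\rfloor$, put
$$H_l=H_0+\alpha\,(Z_{2l-1}+Z_{2l}+Z_{2l-1}Z_{2l}).$$
All these Hamiltonians belong to $\mathcal H(2,\alpha)$. Their Gibbs states are classical distributions, which we denote by $\mathbb P_l$.

Before normalization, the perturbation multiplies the weight of the event $Z_{2l-1}=Z_{2l}=1$ by $e^{-4\beta\alpha}$. Under $\mathbb P_0$ this event has probability $p=(1+e^\beta)^{-2}\le1/4$. Hence
$$\chi:=\chi^2(\mathbb P_l,\mathbb P_0)\le\frac{p\,(4\beta\alpha)^2}{(1-p)^2}\le29\beta^2\alpha^2e^{-2\beta}.$$
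The likelihood ratios for different $l$ are independent under $\mathbb P_0$. So the uniform mixture of the $\mathbb P_l^{\otimes N}$ has chi-square divergence $((1+\chi)^N-1)/n'$ from $\mathbb P_0^{\otimes N}$.

Either kind of learner distinguishes these two distributions with both error probabilities at most $\delta$. By the Cauchy–Schwarz inequality, the divergence is then at least $(1-2\delta)^2/\delta$. Thus $N\chi\ge\log(1+n'/(4\delta))$, which gives the claim. ∎

## Appendix B. Proofs for Section 4

**Proof of Lemma 4.1.** Suppose that $\|\omega-\omega'\|_1\le e^{-R}$. Fix representative Hamiltonians $K$ and $K'$ of the two cells. Let $\lambda\in(0,1/2)$ be a constant, to be chosen at the end.

Below, $C_1$ depends only on $k$ and $d$. The constant $C$ may also depend on $\lambda$, but not on $R$. We write $\approx$ and $\lesssim$ for equality and inequality up to an additive error $e^{C\beta-R}$.

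**Step 1** (*Local Filters*). Let $X$ be supported in $S$, with $\|X\|\le1$. We use the Lieb–Robinson bound for bounded-degree interactions (see Haah et al., 2018). It states that deleting all terms that are not nearby changes $X_H(u)$ by at most $C(C|u|)^R/R!$, which is at most $Ce^{C|u|-R}$.

There are at most $d|S|(kd)^R$ nearby terms. By Duhamel's formula and the choice of mesh, every $H$ in the cell of $K$ therefore satisfies
$$\|X_H(u)-X_K(u)\|\le Ce^{C|u|-R}.\tag{B.1}$$

Put $L=\lceil\lambda^{-2}\rceil\beta$, $\sigma^2=\lambda/L$ and $W=1/\lambda$. For $|c|\le W/2$, let $g_+$ and $g_-$ be the convolutions of the $N(0,\sigma^2)$ density with the indicators of $[c+\lambda,W]$ and $[-W,c-\lambda]$, respectively. For $0\le y\le L$ define
$$p_y=g_+(\operatorname{ad}_K)\,e^{-y(\operatorname{ad}_K-c)}X,\qquad q_y=g_-(\operatorname{ad}_{K'})\,e^{y(\operatorname{ad}_{K'}-c)}X .$$

Completing the square shows that the inverse Fourier transform of $g_\pm(\nu)e^{\mp y(\nu-c)}$ is bounded by $e^{C\beta}e^{-\sigma^2u^2/2}$. Since $\sigma^{-2}\le C\beta$, we have
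$$\int e^{C|u|-\sigma^2u^2/2}\,du\le e^{C\beta}.$$
Thus $\|p_y\|,\|q_y\|\le e^{C\beta}$. By (B.1), replacing $K$ or $K'$ by any member of its cell changes these operators by at most $e^{C\beta-R}$.

For a single Hamiltonian $H$ with Gibbs state $\rho$, define a positive measure $\mu_H$ by
$$\int g\,d\mu_H=\rho\big(X^\dagger g(\operatorname{ad}_H)X\big).$$
For real $g$, the operator $Y=g(\operatorname{ad}_H)X$ satisfies $\rho(Y^\dagger Y)=\int g^2d\mu_H$.

Let $\mu$ and $\mu'$ be the mixtures of these measures corresponding to $\omega$ and $\omega'$. Their masses are at most $1$ and differ by at most $e^{-R}$. Their second moments are at most $C_1$, because $\|[H,X]\|\le2|S|$.

**Step 2** (*Alternating the Equilibrium Identities*). Every Gibbs state satisfies the Kubo–Martin–Schwinger identity
$$\rho(YY')=\rho\big(Y'e^{-\beta\operatorname{ad}_H}Y\big).$$
Apply its complex conjugate to each component of $\omega'$, and the identity itself to each component of $\omega$. Since $\omega$ and $\omega'$ are close, for $0\le y\le L-\beta$ we obtain
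$$\omega(q_y^\dagger p_y)\approx e^{\beta c}\,\omega(p_y\,q_{y+\beta}^\dagger)\approx\omega(q_{y+\beta}^\dagger p_{y+\beta}).$$

The Gaussian Chernoff bound gives, for all $\nu$,
$$g_\pm(\nu)\,e^{\mp L(\nu-c)}\le e^{-L\lambda+L^2\sigma^2/2}\le e^{-1/(2\lambda)}.$$
After $\lceil\lambda^{-2}\rceil$ alternations we therefore have
$$|\omega(q_0^\dagger p_0)|\lesssim\tfrac12\omega(p_L^\dagger p_L)+\tfrac12\omega'(q_L^\dagger q_L)\lesssim e^{-1/\lambda}.$$

**Step 3** (*Comparing Mean Energies*). Writing $X=(X-q_0)+q_0$ gives
$$\int g_+\,d\mu\approx\operatorname{Re}\omega(X^\dagger p_0)\lesssim\frac12\int(1-g_-)^2d\mu'+\frac12\int g_+^2\,d\mu+e^{-1/\lambda}.$$
Both $g_+$ and $g_-$ take values in $[0,1]$. Hence
$$\int g_+\,d\mu\lesssim\int(1-g_-)\,d\mu'+2e^{-1/\lambda}.$$

We have $g_+\ge1-2e^{-1/(2\lambda)}$ on $[c+2\lambda,W/2]$, and the same bound holds for $g_-$ on $[-W/2,c-2\lambda]$. By Chebyshev's inequality, both measures give mass at most $C_1\lambda^2$ to $\{|\nu|>W/2\}$. Therefore
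$$\mu([c+2\lambda,\infty))\lesssim\mu'((c-2\lambda,\infty))+C_1\lambda^2 .$$

Integrate over $|c|\le W/2$. The shifts by $2\lambda$ contribute at most $4\lambda$. Truncating the means at $\pm W/2$ contributes at most $C_1\lambda$. We obtain
$$\int\nu\,d\mu\lesssim\int\nu\,d\mu'+C_1\lambda .$$
The same holds with the cells exchanged. Since $\int\nu\,d\mu\approx\omega(X^\dagger[K,X])$, and likewise for $\mu'$, the difference $V=K-K'$ satisfies
$$|\omega(X^\dagger[V,X])|\lesssim C_1\lambda .$$
By polarization,
$$|\omega(Y[V,X])|\lesssim C_1\lambda\qquad\text{for all contractions }X,Y\text{ supported in }S.\tag{B.2}$$

**Step 4** (*Conclusion*). Let $A$ be a Pauli operator on qubit $j$ that anticommutes with $P$, and let $v_P$ be the coefficient of $P$ in $V$. The operator $AP[V,A]$ is supported in $S$ and has normalized trace $2v_P$. Averaging over the Pauli strings $U$ on $S$ gives
$$2v_P=\mathbb E\,\omega\big(U^\dagger AP[V,A]U\big)=\mathbb E\,\omega\big(U^\dagger AP[V,AU]-U^\dagger APA[V,U]\big).$$
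Since $|v_P|\ge\alpha$, (B.2) implies
$$\alpha\le C_1\lambda+e^{C\beta-R}.$$
Choose $\lambda$ so that $C_1\lambda\le\alpha/2$. Then choose $R=O(\beta)$ so that $e^{C\beta-R}<\alpha/2$. This is a contradiction. ∎

**Proof of Theorem 4.1.** Take $R$ from Lemma 4.1, and consider two cells as in that lemma. By convex separation, there is a two-outcome measurement whose acceptance probabilities on the two cells are separated by a gap of $e^{-R}/2$. Apply it to $N$ copies and threshold the count. Both error probabilities are at most $\exp(-Ne^{-2R}/8)$.

Write $\mathsf F(\sigma,\sigma')=\|\sigma^{1/2}\sigma'^{1/2}\|_1$ for the fidelity, which cannot decrease under a measurement. Any two mixtures of $N$-copy states from these cells therefore have fidelity at most $2\exp(-Ne^{-2R}/16)$. Fidelity is also subadditive in each argument, since
$$\operatorname{tr}(X+Y)^{1/2}\le\operatorname{tr}X^{1/2}+\operatorname{tr}Y^{1/2}\qquad\text{for }X,Y\ge0 .$$

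Fix $P$ and a qubit $j$ on which it acts. Let $\Sigma_0$ and $\Sigma_1$ be arbitrary mixtures of the states $\rho_h^{\otimes N}$, $h\in\mathcal H(d,\alpha)$, with $h_P=0$ and $h_P\ne0$ respectively.

First split each mixture according to the set of terms acting on $j$. This gives at most $(M+1)^d$ parts. For each pair of parts, let $S$ be the union of the supports of these terms, so that $j\in S$ and $|S|\le2kd$. Then split both parts into $(S,R)$-cells.

A cell is specified by at most $e^{CR}$ terms, each with at most $Me^{CR}$ choices of string and grid interval. Hence there are at most $n^{e^{C\beta}}$ pairs of cells in total. Subadditivity yields
$$\mathsf F(\Sigma_0,\Sigma_1)\le2n^{e^{C\beta}}\exp(-Ne^{-2R}/16)\le\Big(\frac{\delta}{2M}\Big)^2=:\delta_0$$
for some $N\le e^{C\beta}\log(n/\delta)$.

The smallest sum of error probabilities for testing $\Sigma_0$ against $\Sigma_1$ is
$$1-\tfrac12\|\Sigma_0-\Sigma_1\|_1\le\mathsf F(\Sigma_0,\Sigma_1).$$
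By the minimax theorem, a single measurement decides whether $h_P=0$, with error probability at most $\delta_0$ for every $h\in\mathcal H(d,\alpha)$.

Apply these $M$ measurements in succession to the same $N$ copies, using the square roots of their effects as Kraus operators. The gentle measurement lemma (Winter, 1999), in its standard sharpened form, states that
$$\|\sigma-E^{1/2}\sigma E^{1/2}\|_1\le2\sqrt{\delta_0}$$
whenever $\sigma$ is a state, $0\le E\le I$ and $\sigma(E)\ge1-\delta_0$. Each map $\sigma\mapsto E^{1/2}\sigma E^{1/2}$ contracts the trace norm. A telescoping sum therefore shows that all $M$ answers are correct with probability at least $1-2M\sqrt{\delta_0}=1-\delta$. ∎
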